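\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb,mathtools}
\usepackage[british]{babel}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\dimH}{dim_H}
\DeclareMathOperator{\dimB}{dim_B}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\one}{\mathbf 1}

\title[A self-similar set with no ergodic measure of full dimension]{A Self-Similar Set with No Ergodic Measure of Full Dimension}
\author{Claude}
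\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Feng and Hu proved that the Hausdorff dimension of the attractor of a conformal iterated function system, with arbitrary overlaps, is the supremum of the dimensions of its ergodic measures. They left open whether the supremum is always attained. We show that it is not, even for finitely many homotheties of $\R^3$. The dimension of our example is a minimum over $t\in[0,1]$, expressed through a pressure function with two branches, and the minimum lies where the branches cross. The construction also gives, for every $q_0\in(0,1)$, a planar self-similar measure whose $L^q$-spectrum is not differentiable at $q_0$.
\end{abstract}
\maketitle

\section{Introduction}
Let $K$ be the attractor of a self-similar iterated function system (IFS) on $\R^d$, and let $\pi$ be the natural projection from the symbolic space onto $K$. Without any separation condition, and in the wider setting of weakly conformal IFSs, Feng and Hu \cite[Theorem 2.13]{FH} proved that
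\begin{equation}\label{eq:var}
 \dimH K=\sup\{\dimH \pi_*\nu:\ \nu\text{ is shift-invariant and ergodic}\}.
\end{equation}
Directly after that theorem they raise the problem of whether the supremum is always attained. We answer it in the negative. We also show that the $L^q$-spectrum of a self-similar measure need not be differentiable on $(0,1)$.

Both results come from IFSs whose maps are of three \emph{types} $e\in\T\coloneqq\{0,1,2\}$. For an integer $a\geq10$ put $b=a+1$ and $N=a^2b^2+1$, so that $a,b,N$ are pairwise coprime. The maps of type $e$ are homotheties of ratio $r_e$, where
\begin{equation}\label{eq:ratios}
 r_0=\frac1{ab},\qquad r_1=\frac{a^2}{N},\qquad r_2=\frac{b^2}{N}.
\end{equation}
The first coordinates of their translations run through a finite set $X_e\subset[0,1)$ of rational numbers, defined in Section~\ref{sec:digits}. We work with two examples throughout.

\begin{example}\label{ex:3d}
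Let $a=1000$, $(M_0,M_1,M_2)=(4000,1,2)$ and $(L_0,L_1,L_2)=(ab,2ab,ab/2)$. Partition $\{m/4003:0\leq m\leq 4002\}$ into sets $Y_0,Y_1,Y_2$ with $\#Y_e=M_e$. For a parameter $\zeta=(\zeta_{e,l})\in[0,1]^{L_0+L_1+L_2}$ consider the following IFS on $\R^3$:
\[
 \mathcal S_\zeta=\big\{v\mapsto r_ev+(x,y,\zeta_{e,l}):\ e\in\T,\ x\in X_e,\ y\in Y_e,\ 1\leq l\leq L_e\big\}.
\]
\end{example}

\begin{example}\label{ex:2d}
Let $a\geq 10$ be arbitrary, let $Y_e=\{e/3\}$, and consider the following IFS on $\R^2$:
\[
 \mathcal S=\big\{v\mapsto r_ev+(x,y):\ e\in\T,\ x\in X_e,\ y\in Y_e\big\}.
\]
\end{example}

For Lebesgue almost every $\zeta$, the attractor in Example~\ref{ex:3d} has dimension
\[
 \dimH K=2+\min_{t\in[0,1]}u(t),
\]
where $u(t)$ is the zero of an explicit pressure function (Section~\ref{sec:pressure}). Every ergodic measure has strictly smaller dimension. This is our main result, Theorem~\ref{thm:main}. The statement on $L^q$-spectra, Theorem~\ref{thm:Lq}, concerns Example~\ref{ex:2d}.

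\subsection{Setup and notation}
For an IFS $\{S_i\}_{i\in\mathcal I}$ we write $\Sigma=\mathcal I^{\N}$, and $\sigma$ denotes the left shift on $\Sigma$. We put $\pi(\mathbf i)=\lim_n S_{i_1}\circ\dots\circ S_{i_n}(0)$, so that $K=\pi(\Sigma)$. The dimension of a Borel probability measure is
\[
 \dimH\mu=\inf\{\dimH F:\ F\text{ Borel},\ \mu(F)=1\}.
\]
For $q>0$ the \emph{$L^q$-spectrum} of $\mu$ is
\[
 \tau_\mu(q)=\liminf_{\delta\to0}\frac{\log\sum_{Q\in\mathcal D_\delta}\mu(Q)^q}{\log\delta},
\]
where $\mathcal D_\delta$ is the grid of half-open cubes of side $\delta$.

For a word $\omega=\omega_1\dots\omega_n\in\T^n$, the prefix of length $k$ is $\omega|_k$, and $\#_e(\omega)$ is the number of occurrences of $e$. For a vector $(v_0,v_1,v_2)$ we write $v_\omega=v_{\omega_1}\cdots v_{\omega_n}$. When $\omega$ is fixed we abbreviate $\rho_k=r_{\omega|_k}$, with $\rho_0=1$. Every $\mathbf i\in\Sigma$ has a sequence of types. The compact set $K_\omega$ consists of the points $\pi(\mathbf i)$ for which this sequence begins with $\omega$.

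The notation $A\lesssim B$ means $A\leq CB$, where $C$ does not depend on the words or scales involved. Dependence on a block length $\ell$ is shown by a subscript.

\section{Model}
All three ratios are at most $1/100$. Hence in both examples every map sends $[0,2]^d$ into itself, and $K\subset[0,2]^d$. The coordinates play different roles, and we describe them in turn.

\subsection{The first coordinate}\label{sec:digits}
Let $X_1=X_2=\{m/N:0\leq m<N\}$, and let $\eta_1=\eta_2$ be the uniform distribution on this set. For type $0$, take $U$ uniformly distributed on $[0,1)$, and let $m(U)\in\{0,\dots,ab-1\}$ be the solution of
\[
 m(U)\equiv\lfloor aU\rfloor \pmod a,\qquad m(U)\equiv\lfloor bU\rfloor\pmod b.
\]
Let $\eta_0$ be the law of $m(U)/(ab)$, and let $X_0$ be its support. Then $m(U)$ is uniformly distributed modulo $a$ and also modulo $b$, although $\#X_0\leq a+b$.

The overlaps in this coordinate are governed by a walk on a quadrant. It counts the factors $a$ and $b$ which the types $1$ and $2$ have put into the numerator of the contraction ratio, and which no later letter of type $0$ has cancelled.

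\begin{definition}[States and defects]\label{def:walk}
A \emph{state} is a pair $(i,j)$ of non-negative integers. The types act on states by
\[
 0\colon(i,j)\mapsto\big((i-1)^+,(j-1)^+\big),\qquad
 1\colon(i,j)\mapsto(i+2,j),\qquad
 2\colon(i,j)\mapsto(i,j+2).
\]
For $\omega\in\T^n$ let $(i_0,j_0)=(0,0)$, and let $(i_k,j_k)$ be the image of $(i_{k-1},j_{k-1})$ under $\omega_k$. Step $k$ is a \emph{defect} if $\omega_k=0$ and $(i_{k-1},j_{k-1})=(0,0)$. The number of defects is denoted by $D(\omega)$.
\end{definition}

We will see that a word without defects fills the first coordinate completely, while each defect reduces the covering number by at least the factor
\[
 \kappa\coloneqq 6/a.
\]

\subsection{The second coordinate}
The sets $Y_e$ are disjoint, so a string $y_1\dots y_n$ over $Y_0\cup Y_1\cup Y_2$ determines its word of types $\omega$. We call $\sum_{k\leq n}\rho_{k-1}y_k$ the \emph{value} of the string.

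\begin{fact}\label{fact:y}
In both examples, if two different strings have the same length and the same ratio $r_\omega=\rho$, then their values differ by at least $10^{-4}\rho$.
\end{fact}
Indeed, if the strings first differ at position $k$, then their values differ by at least $\rho_{k-1}(c-2\max_er_e)$. Here $c=1/4003$ in Example~\ref{ex:3d} and $c=1/3$ in Example~\ref{ex:2d}.

\subsection{The third coordinate}
In Example~\ref{ex:3d}, a word $\omega$ offers $L_\omega$ choices in the third coordinate, and there are about $1/r_\omega$ intervals of length $r_\omega$ to fill. We compare the two numbers by the \emph{surplus}:
\[
 \gamma_e=\log(L_er_e),\qquad \gamma(\omega)=\sum_k\gamma_{\omega_k}=\log(L_\omega r_\omega),\qquad \gamma(p)=\sum_ep_e\gamma_e,
\]
where $p$ is a probability vector on $\T$.

\section{Weights and the pressure function}\label{sec:pressure}
\begin{definition}[Pressure function]\label{def:pressure}
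For a vector of positive weights $w=(w_0,w_1,w_2)$ and $e\in\{1,2\}$ put
\[
 \lambda_e=\Big(\frac{w_0}{2w_e}\Big)^{1/3},\qquad
 \Lambda_e(w)=\frac{w_0}{\lambda_e}+w_e\lambda_e^2+w_{3-e}=\frac{3w_0}{2\lambda_e}+w_{3-e}.
\]
Let $\Lambda(w)=\max\{\Lambda_1(w),\Lambda_2(w)\}$. We call $\log\Lambda$ the \emph{pressure function}. Its two branches come with the probability vectors
\[
 p^{(1)}=\frac{1}{\Lambda_1}\Big(\frac{w_0}{\lambda_1},\,w_1\lambda_1^2,\,w_2\Big),\qquad
 p^{(2)}=\frac{1}{\Lambda_2}\Big(\frac{w_0}{\lambda_2},\,w_1,\,w_2\lambda_2^2\Big).
\]
For $\theta>0$ we say that $w$ is \emph{$\theta$-admissible} if $9\theta<\Lambda(w)/w_0<1/5$.
\end{definition}

Each $\Lambda_e$ is smooth and strictly increasing in every weight. Admissibility implies $\lambda_1,\lambda_2>7$. Directly from the definition, for $e\in\{1,2\}$ and $\omega\in\T^n$,
\begin{equation}\label{eq:tilt}
 p^{(e)}_0=2p^{(e)}_e,\qquad
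 w_\omega=\Lambda_e^n\,p^{(e)}_\omega\,\lambda_e^{\#_0(\omega)-2\#_e(\omega)}.
\end{equation}
The first identity says that the $e$-th coordinate of the walk has no drift under $p^{(e)}$.

For Example~\ref{ex:3d} we use the weights
\begin{equation}\label{eq:weights}
 w_e(u,t)=M_e\,r_e^{\,u}\,(L_er_e)^t,\qquad u,t\in[0,1].
\end{equation}

\begin{lemma}\label{lem:param}
In Example~\ref{ex:3d} the following hold.
\begin{enumerate}[label=(\roman*)]
\item All the vectors $w(u,t)$ are $\kappa$-admissible. For each $t\in[0,1]$ there is a unique $u(t)\in(0,1)$ with $\Lambda(w(u(t),t))=1$, and $u(t)$ is continuous in $t$.
\item There is $t_*\in(1/3,2/3)$ such that $w^*=w(u(t_*),t_*)$ satisfies $w_1^*=w^*_2$. In particular $\Lambda_1(w^*)=\Lambda_2(w^*)=1$.
\item The probability vectors associated with $w^*$ satisfy $\gamma(p^{(1)})>0>\gamma(p^{(2)})$.
\end{enumerate}
\end{lemma}
\begin{proof}
The numbers $abr_1$ and $abr_2$ lie in $(0.998,1.002)$, and
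\[
 \frac{w_1}{w_0}=\frac{2^t(abr_1)^{u+t}}{4000},\qquad
 \frac{w_2}{w_0}=\frac{2^{1-t}(abr_2)^{u+t}}{4000}.
\]
Both quotients therefore lie between $0.99/4000$ and $2.02/4000$, and so
\[
 0.11<\frac{\Lambda_e}{w_0}=\frac32\Big(\frac{2w_e}{w_0}\Big)^{1/3}+\frac{w_{3-e}}{w_0}<0.16\qquad(e=1,2).
\]
As $9\kappa=0.054$, this proves admissibility. We have $w_0=4000$ at $u=0$ and $w_0<0.004$ at $u=1$. So $\Lambda>1$ at $u=0$ and $\Lambda<1$ at $u=1$. Since $\Lambda$ is continuous in $(u,t)$ and strictly decreasing in $u$, part (i) follows.

Next, $w_1/w_2=2^{2t-1}(r_1/r_2)^{u+t}$, and the last factor lies in $(0.99,1]$. Along the curve $u=u(t)$ the quotient is thus less than $1$ at $t=1/3$ and greater than $1$ at $t=2/3$. This gives (ii).

Finally, $\gamma_0=0$, while $\gamma_1$ and $-\gamma_2$ lie in $(0.69,0.70)$. At $w^*$ we have $p^{(e)}_e=\lambda_e^2\,p^{(e)}_{3-e}>49\,p^{(e)}_{3-e}$, which gives (iii).
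\end{proof}

\section{The main theorem}
\begin{theorem}[Main theorem]\label{thm:main}
Let $K$ be the attractor of the IFS $\mathcal S_\zeta$ of Example~\ref{ex:3d}. For Lebesgue almost every $\zeta$,
\begin{equation}\label{eq:dim}
 \dimH K=2+\min_{t\in[0,1]}u(t)=2+u(t_*),
\end{equation}
and every ergodic $\sigma$-invariant probability measure $\nu$ on $\Sigma$ satisfies
\[
 \dimH\pi_*\nu<\dimH K.
\]
\end{theorem}

The same pressure function, evaluated at other weights, computes an $L^q$-spectrum.

\begin{theorem}\label{thm:Lq}
Let $q_0\in(0,1)$. If $a$ is large enough, then the planar IFS of Example~\ref{ex:2d} has a self-similar measure $\mu$, with strictly positive probability vector, such that $\tau_\mu$ is not differentiable at $q_0$.
\end{theorem}

\section{Measures of full dimension, interpretation of the formula}
\subsection{Historical overview}
Under the open set condition, the natural self-similar measure has the dimension of the attractor \cite{Hut}. Feng and Hu \cite{FH} showed that the supremum in \eqref{eq:var} is still attained under the asymptotically weak separation condition. On the line it is also attained when there are no exact overlaps, by the recent proofs of the exact overlaps conjecture \cite{OAI,KK}.

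For non-conformal systems the situation was known to be different. Das and Simmons \cite{DS} constructed a self-affine sponge in $\R^3$ for which \eqref{eq:var} itself fails. Their proof uses digit frequencies which vary with the scale, and so does our lower bound. Their mechanism, however, needs different contraction rates in different directions, which a self-similar system does not have.

Turning to the $L^q$-spectrum, it is analytic for separated self-similar measures \cite{CM}. It is differentiable on $(0,\infty)$ for equicontractive systems of finite type on the line \cite{Feng}. Overlaps can produce corners at negative $q$, see \cite{LW}, and at $q>1$, as Shmerkin's formula \cite{Sh} shows (see the discussion in \cite{BF}). Barral and Feng \cite[Theorem 1.1]{BF} proved differentiability on $(0,1]$ for every \emph{dimensional regular} IFS on $\R^d$. This means that for each positive probability vector, the dimension of the self-similar measure is the minimum of $d$ and its similarity dimension. Theorem~\ref{thm:Lq} shows that their conclusion does not extend to all self-similar systems.

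Dimension formulas involving a minimum over $t\in[0,1]$ appear for projections of random Cantor sets in the work of Dekking and Grimmett \cite{DG} and Falconer \cite{FalP}. Orgov\'anyi and Simon \cite{OS} proved such a formula for overlapping random self-similar sets. Like these papers, we obtain the upper bound from the inequality $\min\{1,x\}\leq x^t$.

Our other tools are classical too. We use zeros of digit polynomials, as in Kenyon \cite{Ken}, and a Lyapunov function for a walk on a quadrant, as in \cite{FMM}. We also use Loynes' construction of a stationary queue \cite{Loy}, the cycle lemma \cite{DM}, and Falconer's averaging over translations \cite{FalA}.

\subsection{Meaning and implications of Theorem~\ref{thm:main}}
We first give an informal explanation, which is not used in the proofs. Defects are expensive, so a large subset of $K$ has to keep the walk away from $(0,0)$. It is enough to keep one coordinate of the walk positive, and the best type frequencies for the two choices are $p^{(1)}$ and $p^{(2)}$. The first overfills the third coordinate and the second underfills it. The full dimension is reached by following $p^{(1)}$ for a long time and then spending the accumulated surplus while following $p^{(2)}$. An ergodic measure which balances the surplus in this way must switch between the two regimes with positive frequency, and switching loses dimension.

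Feng and Hu define a \emph{projection entropy} $h_\pi(\nu)$ for every invariant measure $\nu$. Let $\chi(\nu)$ be the Lyapunov exponent of $\nu$, that is, the mean of $-\log r_{\omega_1}$. They show that $\dimH K$ is also the supremum of $h_\pi(\nu)/\chi(\nu)$ over all invariant measures, and their problem concerns this supremum as well.

\begin{corollary}\label{cor}
For almost every $\zeta$ in Example~\ref{ex:3d} the following hold.
\begin{enumerate}[label=(\roman*)]
\item $h_\pi(\nu)/\chi(\nu)<\dimH K$ for every $\sigma$-invariant probability measure $\nu$.
\item $\dimH\pi_*\nu<\dimH K$ whenever $\nu$ is invariant and ergodic under some power $\sigma^k$. Thus no iterate of the IFS has an ergodic measure of full dimension.
\end{enumerate}
\end{corollary}
\begin{proof}
For ergodic $\nu$ we have $\dimH\pi_*\nu=h_\pi(\nu)/\chi(\nu)$ by \cite[Theorem 2.8]{FH}. Hence $h_\pi(\nu)<\chi(\nu)\dimH K$ by Theorem~\ref{thm:main}. By \cite[Theorem 2.2(ii)]{FH}, the projection entropy of an invariant measure is the average of the projection entropies of its ergodic components. The same is true of $\chi$, and (i) follows. For (ii), the measure $\bar\nu=\frac1k\sum_{m=0}^{k-1}\sigma^m_*\nu$ is $\sigma$-invariant and ergodic, and $\nu\leq k\bar\nu$. So $\dimH\pi_*\nu\leq\dimH\pi_*\bar\nu<\dimH K$.
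\end{proof}

\begin{remark}
We do not exhibit an explicit $\zeta$. We also do not know whether an example as in Theorem~\ref{thm:main} exists in $\R$ or $\R^2$, or one as in Theorem~\ref{thm:Lq} exists in $\R$.
\end{remark}

\section{Preliminaries}
The four lemmas of this section apply to both examples.

\subsection{The size of the first coordinate}
\begin{lemma}[Words without defects]\label{lem:full}
Let $\omega\in\T^n$ with $D(\omega)=0$. Let $x_1,\dots,x_n$ be independent, with $x_k$ of law $\eta_{\omega_k}$, and put $\xi=\sum_{k=1}^n\rho_{k-1}x_k$. Then for every interval $I$,
\[
 \mathbb P(\xi\in I)\leq|I|+r_\omega .
\]
\end{lemma}
\begin{proof}
Let $U'$ be uniform on $[0,1]$ and independent of the $x_k$. It suffices to show that $\xi+\rho_nU'$ is uniformly distributed modulo $1$, because $\xi\in I$ implies $\xi+\rho_nU'\in I+[0,\rho_n]$.

Write $\widehat\eta_e(h)=\int\exp(2\pi\mathrm ihx)\,d\eta_e(x)$. Fix an integer $h\neq0$ and put $h_k=h\rho_k$. The $h$-th Fourier coefficient of the law of $\xi+\rho_nU'$ is
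\begin{equation}\label{eq:fourier}
 \prod_{k=1}^n\widehat\eta_{\omega_k}(h_{k-1})\cdot\int_0^1\exp(2\pi\mathrm ih_nx)\,dx .
\end{equation}
Suppose that none of the first $n$ factors vanishes. We claim that $h_k\in a^{i_k}b^{j_k}\Z$ for all $k\leq n$. This is clear for $k=0$. Assume it for $k-1$, and write $(i,j)=(i_{k-1},j_{k-1})$.

Let $\omega_k=1$. The function $\widehat\eta_1$ vanishes at the integers not divisible by $N$, so $N$ divides $h_{k-1}$. As $N$ is coprime to $ab$, we get $h_k=a^2h_{k-1}/N\in a^{i+2}b^j\Z$. The case $\omega_k=2$ is the same.

Let $\omega_k=0$. The step is not a defect, so $i\geq1$ or $j\geq1$. If $i\geq1$, then $h'=h_{k-1}/a$ is an integer and
\[
 \widehat\eta_0(h_{k-1})=\mathbb E\exp\big(2\pi\mathrm ih'm(U)/b\big).
\]
Since $m(U)$ is uniform modulo $b$ and this factor is non-zero, $b$ divides $h'$. If $j\geq1$, the same argument applies with $a$ and $b$ exchanged. In both cases $h_{k-1}$ is divisible by $ab$, and hence by $a^{\max\{i,1\}}b^{\max\{j,1\}}$. So $h_k=h_{k-1}/(ab)\in a^{(i-1)^+}b^{(j-1)^+}\Z$.

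This proves the claim. In particular $h_n$ is a non-zero integer, and the integral in \eqref{eq:fourier} vanishes. Thus \eqref{eq:fourier} is zero for every $h\neq0$.
\end{proof}

\begin{lemma}[The cost of defects]\label{lem:thin}
For every word $\omega$, the projection of $K_\omega$ to the first coordinate can be covered by at most $3\kappa^{D(\omega)}/r_\omega$ intervals of length $r_\omega$.
\end{lemma}
\begin{proof}
Let $A_k=\{\sum_{m=1}^k\rho_{m-1}x_m:x_m\in X_{\omega_m}\}$, with $A_0=\{0\}$, and let $\mathcal L_k=\rho_ka^{-i_k}b^{-j_k}\Z$. Then
\[
 \mathcal L_k=
 \begin{cases}
  N^{-1}\mathcal L_{k-1},&\omega_k\in\{1,2\},\\
  \rho_{k-1}\,a^{-\max\{i_{k-1},1\}}\,b^{-\max\{j_{k-1},1\}}\,\Z,&\omega_k=0.
 \end{cases}
\]
In each case $\mathcal L_k$ contains both $\mathcal L_{k-1}$ and $\rho_{k-1}X_{\omega_k}$. By induction $A_k\subset\mathcal L_k$.

Put $v_k=\rho_k\#A_k$, so $v_0=1$. Let $m\leq k$, and suppose that $(i_k,j_k)=(0,0)$. Then $A_k\subset(A_m+[0,2\rho_m])\cap\rho_k\Z$, and therefore $v_k\leq3v_m$. If step $k+1$ is a defect, it follows that
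\[
 v_{k+1}\leq\frac{a+b}{ab}\,v_k\leq\kappa\,v_m .
\]
Apply this to each defect, taking for $m$ the previous defect, or $m=0$ for the first one. We obtain $v_{k}\leq\kappa^{D(\omega)}$, where $k$ is now the last defect, or $k=0$ if there is none. The projection of $K_\omega$ lies in $A_k+[0,2\rho_k]$. This set is covered by at most $3v_k/r_\omega$ intervals of length $r_\omega$.
\end{proof}

\subsection{Sums over words}
The next lemma is the central estimate. Once defects are penalised, no way of alternating between the two coordinates of the walk does better than the better branch of the pressure. Moreover, time spent in a bounded region costs a definite amount.

For a set $F$ of states and $\omega\in\T^n$, let $V_F(\omega)=\#\{0\leq k<n:(i_k,j_k)\in F\}$.

\begin{lemma}\label{lem:sum}
Let $w$ be $\theta$-admissible. For every finite set $F$ of states there is $\beta>1$ such that for all $n$,
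\[
 \sum_{\omega\in\T^n}w_\omega\,\theta^{D(\omega)}\beta^{V_F(\omega)}\leq\Lambda(w)^n .
\]
In particular $\sum_{\omega\in\T^n}w_\omega\theta^{D(\omega)}\leq\Lambda(w)^n$.
\end{lemma}
\begin{proof}
For a function $f$ on the states define
\[
 Tf(i,j)=w_0\,\theta^{\one\{i=j=0\}}f\big((i-1)^+,(j-1)^+\big)+w_1f(i+2,j)+w_2f(i,j+2).
\]
We take
\[
 f(i,j)=\lambda_1^i+\lambda_2^j-\tfrac54,
\]
so that $f\geq f(0,0)=\frac34$. We claim that $Tf<\Lambda f$ at every state. Note that
\[
 w_0\lambda_1^{(i-1)^+}+w_1\lambda_1^{i+2}+w_2\lambda_1^i\leq\Lambda_1\lambda_1^i+w_0\one\{i=0\},
\]
and that the corresponding inequality holds for $\lambda_2^j$. If $(i,j)\neq(0,0)$, then at most one of $i,j$ is zero. Using $\Lambda<w_0/5$, we get
\[
 Tf(i,j)\leq\Lambda(\lambda_1^i+\lambda_2^j)+w_0-\tfrac54w_0
 =\Lambda f(i,j)+\tfrac54\Lambda-\tfrac14w_0<\Lambda f(i,j).
\]
At the origin we use $\theta w_0<\Lambda/9$ and $w_e\lambda_e^2=w_0/(2\lambda_e)\leq\Lambda/3$ for $e=1,2$. These give
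\[
 Tf(0,0)\leq\tfrac34\theta w_0+w_1\lambda_1^2+w_2\lambda_2^2<\tfrac1{12}\Lambda+\tfrac23\Lambda=\Lambda f(0,0).
\]
This proves the claim. As $F$ is finite, there is $\beta>1$ with $\beta^{\one_F}Tf\leq\Lambda f$ at every state. Iterating this inequality $n$ times from $(0,0)$ yields
\[
 \sum_{\omega\in\T^n}w_\omega\theta^{D(\omega)}\beta^{V_F(\omega)}f(i_n,j_n)\leq\Lambda^nf(0,0).
\]
Since $f(i_n,j_n)\geq f(0,0)$, the lemma follows.
\end{proof}

In the other direction, each branch of the pressure is realised by words without defects. Call a word \emph{safe} if, whichever state it starts from, it never takes a step of type $0$ from $(0,0)$. A concatenation of safe words has no defects.

\begin{lemma}\label{lem:blocks}
Let $e\in\{1,2\}$ and suppose that $\Lambda_e(w)=1$. For all large $\ell$ there is a set $\mathcal B_e\subset\T^\ell$ of safe words with the following properties.
\begin{enumerate}[label=(\roman*)]
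\item All words of $\mathcal B_e$ have the same vector of letter counts, and this vector is $\ell p^{(e)}+O(1)$.
\item $\sum_{\omega\in\mathcal B_e}w_\omega\geq\ell^{-3}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By symmetry let $e=1$. Put $m=\lfloor\ell p^{(1)}_1\rfloor$, and let $\mathcal W$ be the set of words with letter counts $(2m,m,\ell-3m)$. By \eqref{eq:tilt}, these counts are $\ell p^{(1)}+O(1)$, and $w_\omega=p^{(1)}_\omega$ on $\mathcal W$. Stirling's formula gives $\sum_{\omega\in\mathcal W}w_\omega\gtrsim\ell^{-1}$.

For $\omega\in\mathcal W$ let $H_k=2\#_1(\omega|_k)-\#_0(\omega|_k)$, so that $H_0=H_\ell=0$. Let $\mathcal B_1$ consist of the words of $\mathcal W$ with $H_k\geq0$ for all $k$. Every word of $\mathcal W$ has a cyclic rotation in $\mathcal B_1$, namely one that starts just after a minimum of $H$. Hence $\#\mathcal B_1\geq\#\mathcal W/\ell$, which gives (ii) for large $\ell$.

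From any initial state, the first coordinate of the walk after $k$ steps is at least $H_k$. If $\omega\in\mathcal B_1$ and $\omega_k=0$, then $H_{k-1}=H_k+1\geq1$. So $\omega$ is safe.
\end{proof}

Let $\Omega=\mathcal B_{e_1}\cdots\mathcal B_{e_k}$ be the set of concatenations of blocks taken from $k$ such sets in a fixed order. All its words have the same ratio $\rho\leq\exp(-k\ell)$, and so
\begin{equation}\label{eq:blocks}
 \sum_{\omega\in\Omega}w_\omega\geq\ell^{-3k}\geq\rho^{\,\varepsilon_\ell},\qquad\text{where }\varepsilon_\ell\coloneqq\frac{3\log\ell}{\ell}.
\end{equation}

\section{Proof of Theorem~\ref{thm:main}}
Put $s=2+u(t_*)$. We first bound the dimension of the attractor from above. We then show that each ergodic measure has dimension less than $s$. These two steps are valid for every $\zeta$. Finally we prove that $\dimH K\geq s$ for almost every $\zeta$.

\subsection{Proof of the upper bound}\label{sec:upper}
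Let $C(\omega)$ be the least number of cubes of side $r_\omega$ needed to cover $K_\omega$. The projections of $K_\omega$ to the second and third coordinates are covered by $M_\omega$ and $L_\omega$ intervals of length $2r_\omega$, respectively. The third projection also lies in $[0,2]$. Together with Lemma~\ref{lem:thin}, this gives
\[
 C(\omega)\lesssim\kappa^{D(\omega)}r_\omega^{-1}\cdot M_\omega\cdot r_\omega^{-1}\min\{1,\exp\gamma(\omega)\}.
\]
For $t\in[0,1]$ and $g\in\R$ we have $\min\{0,g\}\leq tg-\min\{t,1-t\}|g|$. So with $w=w(u(t),t)$,
\begin{equation}\label{eq:cover}
 C(\omega)\,r_\omega^{2+u(t)}\lesssim w_\omega\,\kappa^{D(\omega)}\exp\big(-\min\{t,1-t\}\,|\gamma(\omega)|\big).
\end{equation}
By Lemmas~\ref{lem:param}(i) and~\ref{lem:sum}, the right-hand sides sum to at most $1$ over $\T^n$, for every $n$. The sets $K_\omega$ with $\omega\in\T^n$ cover $K$, and therefore
\begin{equation}\label{eq:upper}
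 \dimH K\leq2+u(t)\qquad\text{for every }t\in[0,1].
\end{equation}

\subsection{Proof of the strict inequality for ergodic measures}\label{sec:ergodic}
From now on $w=w^*$, so that $\Lambda_1=\Lambda_2=1$. Put
\[
 W(\omega)=w_\omega\,\kappa^{D(\omega)}\exp(-|\gamma(\omega)|/3).
\]
As $t_*\in(1/3,2/3)$, inequality \eqref{eq:cover} gives $C(\omega)r_\omega^s\lesssim W(\omega)$.

\begin{lemma}\label{lem:typical}
Let $\nu$ be an ergodic measure on $\Sigma$. There are $c>0$ and sets $G_n\subset\T^n$ such that
\begin{enumerate}[label=(\roman*)]
\item the sequence of types $\omega$ of $\nu$-almost every $\mathbf i$ satisfies $\omega|_n\in G_n$ for all large $n$;
\item $\sum_{\omega\in G_n}W(\omega)\leq2\exp(-cn)$ for all $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Under $\nu$ the types form a stationary ergodic sequence. Let $p$ be the distribution of $\omega_1$. At least one of the following three cases occurs.

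\smallskip
\textbf{Case 1: $\gamma(p)\neq0$.} Let $G_n$ consist of the words with $|\gamma(\omega)|\geq n|\gamma(p)|/2$. The ergodic theorem gives (i). Lemma~\ref{lem:sum} gives (ii) with $c=|\gamma(p)|/6$.

\smallskip
\textbf{Case 2: $\gamma(p)=0$, and $2p_e\geq p_0$ for some $e\in\{1,2\}$.} By Lemma~\ref{lem:param}(iii) we have $p\neq p^{(e)}$. Put $\delta=\|p-p^{(e)}\|_\infty>0$, and let $0<\varepsilon<\delta/2$. Let $G_n$ consist of the words whose vector of letter frequencies is within $\varepsilon$ of $p$ in the maximum norm. The ergodic theorem again gives (i).

For $\omega\in G_n$ we have $\#_0(\omega)-2\#_e(\omega)\leq3\varepsilon n$. So by \eqref{eq:tilt},
\[
 W(\omega)\leq w_\omega\leq\lambda_e^{3\varepsilon n}p^{(e)}_\omega .
\]
Choose a letter at which $p$ and $p^{(e)}$ differ by $\delta$. In every word of $G_n$, the frequency of this letter differs by at least $\delta/2$ from its probability under $p^{(e)}$. By Hoeffding's inequality \cite{Hoe}, this has probability at most $2\exp(-\delta^2n/2)$ for $n$ independent letters of law $p^{(e)}$. Hence
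\[
 \sum_{\omega\in G_n}W(\omega)\leq2\lambda_e^{3\varepsilon n}\exp(-\delta^2n/2).
\]
For small enough $\varepsilon$ this gives (ii).

\smallskip
\textbf{Case 3: $2p_1<p_0$ and $2p_2<p_0$.} Extend the types to a two-sided stationary ergodic sequence $(\omega_k)_{k\in\Z}$, and put $\Delta_k=2\cdot\one\{\omega_k=1\}-\one\{\omega_k=0\}$. From $i_k=(i_{k-1}+\Delta_k)^+$ we get
\[
 i_k=\max_{0\leq m\leq k}\sum_{m<h\leq k}\Delta_h\ \leq\ I_k\coloneqq\sup_{-\infty<m\leq k}\ \sum_{m<h\leq k}\Delta_h .
\]
The mean of $\Delta_k$ is $2p_1-p_0<0$, so $I_k$ is almost surely finite by the ergodic theorem. In the same way $j_k\leq J_k<\infty$, where $J_k$ is defined with type $2$ in place of type $1$. The sequence $(I_k,J_k)$ is stationary and ergodic.

Choose $R$ so that $(I_0,J_0)$ lies in $F=\{0,\dots,R\}^2$ with probability greater than $1/2$. Let $G_n$ consist of the words with $V_F(\omega)\geq n/2$. Since $(I_k,J_k)\in F$ implies $(i_k,j_k)\in F$, the ergodic theorem gives (i). With $\beta>1$ from Lemma~\ref{lem:sum}, we have $\sum_{\omega\in G_n}W(\omega)\leq\beta^{-n/2}$, which gives (ii).
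\end{proof}

Given an ergodic $\nu$, take $c$ and $G_n$ from Lemma~\ref{lem:typical}. The Borel set
\[
 E=\bigcap_{m\geq1}\ \bigcup_{n\geq m}\ \bigcup_{\omega\in G_n}K_\omega
\]
has full $\pi_*\nu$-measure. Choose $\varepsilon\in(0,1)$ with $(\min_er_e)^{-\varepsilon}\leq\exp(c/2)$. Then
\[
 \sum_{n\geq m}\sum_{\omega\in G_n}C(\omega)\,r_\omega^{s-\varepsilon}\lesssim\sum_{n\geq m}\exp(-cn/2),
\]
which tends to $0$ as $m\to\infty$. Hence $\mathcal H^{s-\varepsilon}(E)=0$, and
\begin{equation}\label{eq:strict}
 \dimH\pi_*\nu\leq s-\varepsilon<s .
\end{equation}

\subsection{Proof of the lower bound}\label{sec:lower}
By a theorem of Falconer \cite{FalQ}, the box dimension of every self-similar set exists and equals its Hausdorff dimension (see also \cite[Theorem 2.13]{FH}). It is therefore enough to count grid cubes along some sequence of scales.

We begin with the third coordinate. For $\omega\in\T^n$ and a string $\mathbf l=(l_1,\dots,l_n)$ with $1\leq l_k\leq L_{\omega_k}$, put $z(\mathbf l)=\sum_k\rho_{k-1}\zeta_{\omega_k,l_k}$. Let $Q_\omega(\zeta)$ be the proportion of ordered pairs $(\mathbf l,\mathbf l')$ with $|z(\mathbf l)-z(\mathbf l')|\leq r_\omega$. By the Cauchy--Schwarz inequality, the points $z(\mathbf l)$ meet at least $1/Q_\omega(\zeta)$ grid intervals of length $r_\omega$.

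\begin{lemma}\label{lem:z}
For every $\omega\in\T^n$,
\[
 \int Q_\omega(\zeta)\,d\zeta\leq4\,r_\omega\sum_{k=0}^n\exp\big(-\gamma(\omega|_k)\big).
\]
\end{lemma}
\begin{proof}
Suppose that $\mathbf l$ and $\mathbf l'$ first differ at position $k+1$. Then $z(\mathbf l)-z(\mathbf l')$ is a linear function of $\zeta$, in which the coefficient of $\zeta_{\omega_{k+1},l_{k+1}}$ is at least $\rho_k-\sum_{m>k}\rho_m\geq\rho_k/2$. So the set of $\zeta$ with $|z(\mathbf l)-z(\mathbf l')|\leq r_\omega$ has measure at most $4r_\omega/\rho_k$. The proportion of such pairs is at most $1/L_{\omega|_k}$, and so they contribute at most $4r_\omega\exp(-\gamma(\omega|_k))$. The pairs with $\mathbf l=\mathbf l'$ contribute $1/L_\omega=r_\omega\exp(-\gamma(\omega))$.
\end{proof}

Since $\Lambda_1=\Lambda_2=1$, Lemma~\ref{lem:blocks} applies to both branches. Fix a large $\ell$. By Lemmas~\ref{lem:blocks}(i) and~\ref{lem:param}(iii), all words of $\mathcal B_1$ have the same surplus $g_1>0$, and all words of $\mathcal B_2$ have the same surplus $-g_2<0$. For $k\geq1$ let
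\[
 \Omega_k=\mathcal B_1^{\,k}\,\mathcal B_2^{\,\lfloor kg_1/g_2\rfloor}.
\]
The words of $\Omega_k$ have no defects. They have a common length $n\geq k$, a common ratio $\rho\leq\exp(-n)$, and a common value of $M_\omega$.

The surplus of a prefix consisting of whole blocks is non-negative, and $|\gamma_e|<1$ for each $e$. Hence for $\omega\in\Omega_k$,
\begin{equation}\label{eq:surplus}
 \gamma(\omega|_m)\geq-\ell\quad(0\leq m\leq n),\qquad \gamma(\omega)<g_2\leq\ell .
\end{equation}
By \eqref{eq:weights}, \eqref{eq:blocks} and the second part of \eqref{eq:surplus},
\begin{equation}\label{eq:count}
 \sum_{\omega\in\Omega_k}M_\omega=\rho^{-u(t_*)}\sum_{\omega\in\Omega_k}w_\omega\exp(-t_*\gamma(\omega))\gtrsim_\ell\rho^{-u(t_*)+\varepsilon_\ell}.
\end{equation}

By Lemma~\ref{lem:z} and the first part of \eqref{eq:surplus}, the average of $Q_\omega(\zeta)$ over $\Omega_k$ has integral $\lesssim_\ell n\rho$. By Markov's inequality, this average exceeds $n^3\rho$ on a set of measure $\lesssim_\ell k^{-2}$. By the Borel--Cantelli lemma, for almost every $\zeta$ it is at most $n^3\rho$ for all large $k$. Fix a $\zeta$ for which this holds for every large $\ell$. Then for large $k$, at least half of the words of $\Omega_k$ satisfy $Q_\omega(\zeta)\leq2n^3\rho$. Call these words \emph{good}.

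Consider the images of the origin under the compositions of $n$ maps whose word of types is good. Each such point is within $4\rho$ of $K$. For a fixed good word, the translations in the three coordinates can be chosen independently of each other. Moreover:
\begin{itemize}
\item the first coordinates meet at least $1/(2\rho)$ grid intervals of length $\rho$, by Lemma~\ref{lem:full};
\item the third coordinates meet at least $1/(2n^3\rho)$ such intervals;
\item the second coordinates take $M_\omega$ values, and by Fact~\ref{fact:y} the values arising from all the good words together are $10^{-4}\rho$-separated.
\end{itemize}
By \eqref{eq:count}, the number of cubes of $\mathcal D_\rho$ which meet $K$ is therefore
\[
 \gtrsim n^{-3}\rho^{-2}\sum_{\omega\in\Omega_k}M_\omega\gtrsim_\ell n^{-3}\rho^{-s+\varepsilon_\ell}.
\]
As $n\leq\log(1/\rho)$, letting $k\to\infty$ gives $\dimB K\geq s-\varepsilon_\ell$. Letting $\ell\to\infty$, we obtain
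\begin{equation}\label{eq:lower}
 \dimH K=\dimB K\geq s\qquad\text{for almost every }\zeta .
\end{equation}

\subsection{Conclusion of the proof of Theorem~\ref{thm:main}}
By \eqref{eq:upper} and \eqref{eq:lower}, for almost every $\zeta$,
\[
 s\leq\dimH K\leq2+\min_{t\in[0,1]}u(t)\leq2+u(t_*)=s .
\]
This is \eqref{eq:dim}. The assertion about ergodic measures is then \eqref{eq:strict}.\qed

\section{Proof of Theorem~\ref{thm:Lq}}
We now work in Example~\ref{ex:2d}. Let $\alpha=(\alpha_0,\alpha_1,\alpha_2)$ be a positive probability vector. Give the map of type $e$ with translation $(x,e/3)$ the probability $\alpha_e\eta_e(\{x\})$, and let $\mu$ be the resulting self-similar measure. Let $\mu_\omega$ be the law of $\pi(\mathbf i)$ conditioned on the types of $\mathbf i$ beginning with $\omega$. This is a probability measure on $K_\omega$.

\begin{lemma}\label{lem:tau}
Let $q\in(0,1)$ and $u\in\R$, and put $w_e=\alpha_e^qr_e^u$. If $w$ is $\kappa^{1-q}$-admissible and $\Lambda(w)=1$, then $\tau_\mu(q)=q-1-u$.
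\end{lemma}
\begin{proof}
Let $\delta>0$ be small, and let $\Gamma$ be the set of words $\omega$ with $r_\omega\leq\delta$ whose proper prefixes all have ratio greater than $\delta$. Then $\mu=\sum_{\omega\in\Gamma}\alpha_\omega\mu_\omega$. The words of $\Gamma$ have $r_\omega\gtrsim\delta$ and length $\lesssim\log(1/\delta)$.

The second projection of $K_\omega$ has diameter at most $2r_\omega$. So by Lemma~\ref{lem:thin}, for $\omega\in\Gamma$ the set $K_\omega$ meets $\lesssim\kappa^{D(\omega)}/\delta$ squares of $\mathcal D_\delta$. The subadditivity of $x\mapsto x^q$, H\"older's inequality and Lemma~\ref{lem:sum} now give
\begin{align*}
 \sum_{Q\in\mathcal D_\delta}\mu(Q)^q
 &\leq\sum_{\omega\in\Gamma}\alpha_\omega^q\sum_{Q\in\mathcal D_\delta}\mu_\omega(Q)^q
 \lesssim\sum_{\omega\in\Gamma}\alpha_\omega^q\big(\kappa^{D(\omega)}/\delta\big)^{1-q}\\
 &\lesssim\delta^{q-1-u}\sum_{\omega\in\Gamma}w_\omega\kappa^{(1-q)D(\omega)}
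 \lesssim\delta^{q-1-u}\log(1/\delta).
\end{align*}
Hence $\tau_\mu(q)\geq q-1-u$.

For the converse, choose $e\in\{1,2\}$ with $\Lambda_e(w)=1$. Take $\mathcal B_e$ from Lemma~\ref{lem:blocks}, let $\Omega=\mathcal B_e^{\,k}$, and let $\rho$ be the common ratio of its words. Let $\omega\in\Omega$. Under $\mu_\omega$, the first coordinate is the variable $\xi$ of Lemma~\ref{lem:full} plus a number in $[0,2\rho]$. So $\mu_\omega(Q)\leq4\rho$ for every $Q\in\mathcal D_\rho$, and consequently $\sum_Q\mu_\omega(Q)^q\geq(4\rho)^{q-1}$.

By Fact~\ref{fact:y}, each $Q\in\mathcal D_\rho$ meets a bounded number of the sets $K_\omega$ with $\omega\in\Omega$. Since $\mu\geq\alpha_\omega\mu_\omega$ for every $\omega$, we conclude from \eqref{eq:blocks} that
\[
 \sum_{Q\in\mathcal D_\rho}\mu(Q)^q\gtrsim\sum_{\omega\in\Omega}\alpha_\omega^q\sum_{Q\in\mathcal D_\rho}\mu_\omega(Q)^q
 \gtrsim\rho^{q-1-u}\sum_{\omega\in\Omega}w_\omega\geq\rho^{q-1-u+\varepsilon_\ell}.
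\]
Letting first $k$ and then $\ell$ tend to infinity gives $\tau_\mu(q)\leq q-1-u$.
\end{proof}

It remains to place the crossing of the two branches at $q_0$. Let
\[
 \bar w=\tfrac1{301}(2000,1,1).
\]
For this vector $\lambda_1=\lambda_2=10$, $\Lambda_1=\Lambda_2=1$ and $\Lambda/\bar w_0=0.1505$. Its probability vectors are
\[
 p^{(1)}=\tfrac1{301}(200,100,1),\qquad p^{(2)}=\tfrac1{301}(200,1,100).
\]
Take $a$ so large that $9\kappa^{1-q_0}<0.15$. Then $\bar w$ is $\kappa^{1-q_0}$-admissible.

As $u$ runs through $\R$, the sum $\sum_e(\bar w_er_e^{-u})^{1/q_0}$ increases continuously from $0$ to $\infty$. Let $u_0$ be the point where it equals $1$, and define
\[
 \alpha_e=(\bar w_er_e^{-u_0})^{1/q_0}.
\]
Then the weights $w_e=\alpha_e^qr_e^u$ equal $\bar w_e$ at $(q,u)=(q_0,u_0)$.

Differentiating the formula in Definition~\ref{def:pressure} shows that $\partial\log\Lambda_j/\partial\log w_e=p^{(j)}_e$ for $j\in\{1,2\}$ and $e\in\T$. Put $\chi_j=-\sum_ep^{(j)}_e\log r_e>0$. By the implicit function theorem, the equation $\Lambda_j(w)=1$ defines a smooth function $u=u_j(q)$ near $q_0$, with $u_j(q_0)=u_0$ and
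\[
 u_j'(q_0)=\frac1{\chi_j}\sum_ep^{(j)}_e\log\alpha_e=\frac1{q_0}\Big(u_0+\frac1{\chi_j}\sum_ep^{(j)}_e\log\bar w_e\Big).
\]
The last sum equals $\frac{200}{301}\log2000-\log301<0$ for both values of $j$. On the other hand, $\chi_1-\chi_2=\frac{99}{301}\log(r_2/r_1)\neq0$. Therefore $u_1'(q_0)\neq u_2'(q_0)$.

Both $\Lambda_1$ and $\Lambda_2$ decrease in $u$, so $\Lambda(w)=1$ at $u=\max\{u_1(q),u_2(q)\}$. Admissibility is an open condition, so Lemma~\ref{lem:tau} applies for all $q$ near $q_0$ and gives
\[
 \tau_\mu(q)=q-1-\max\{u_1(q),u_2(q)\}.
\]
The two functions agree at $q_0$ and have different derivatives there. Hence $\tau_\mu$ is not differentiable at $q_0$.\qed

\end{document}
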